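\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CW}{\mathrm{CW}_{2}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hL}{\widehat{\Lambda}}

\title{Topological Field Theories and the Andrews--Curtis Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every topological quantum field theory of $2$-complexes is an invariant of simple homotopy type, with no assumption of semisimplicity or unitarity and in every characteristic. Such theories, which Quinn proposed as a way to disprove the Andrews--Curtis conjecture, therefore cannot detect a counterexample to it, nor to its generalized form. For complexes with finite first homology we determine exactly what they do detect, in terms of classical field theories valued in spans with local systems.

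By the same method, no $4$-dimensional TQFT distinguishes $S^4$ from the homotopy sphere associated to a balanced presentation of the trivial group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The purpose of this paper is to decide whether topological quantum field theories (TQFTs) can detect counterexamples to the Andrews--Curtis conjecture. We will show that they cannot.

Our setting resembles the picture developed by Haugseng \cite{Hau}: gluing is composition of cospans, every object of a category of cospans is dualizable, and classical field theories take values in spans equipped with local systems. We will see that for $2$-complexes, dualizability forces the invariants of an \emph{arbitrary} TQFT to be determined by one explicit family of such classical theories. We describe this family using the $1$-categorical part of this picture.

\subsection{The Andrews--Curtis Conjecture and Cospans}
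A \emph{$3$-deformation} between finite $2$-complexes is a sequence of elementary expansions and collapses involving cells of dimension at most $3$. The Andrews--Curtis conjecture \cite{AC}, in its stable form, is equivalent to the assertion that every finite contractible $2$-complex $3$-deforms to a point \cite{Wri}. The \emph{generalized} conjecture asserts that simple homotopy equivalent finite $2$-complexes are related by a $3$-deformation. Quinn \cite{Qui} proposed to look for counterexamples using field theories of the following kind.

\begin{defn}
Let $\CW$ be the category whose objects are finite graphs, and where a morphism from $Y$ to $Y'$ is a cospan $Y\to K\leftarrow Y'$ exhibiting $Y\amalg Y'$ as a subcomplex of a finite complex $K$ of dimension at most $2$, taken up to $3$-deformation relative to $Y\amalg Y'$. Composition is given by pushout, identities by cylinders, and the tensor product by disjoint union.

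Let $k$ be a Noetherian commutative ring. A \emph{linear target} is a $k$-linear symmetric monoidal category in which $\Hom(\one,X)$ is a finitely generated $k$-module whenever $X$ is dualizable. A \emph{TQFT of $2$-complexes} is a symmetric monoidal functor from $\CW$ to a linear target.
\end{defn}

Linear targets include vector spaces and super vector spaces over any field, symmetric tensor categories, the derived category of $k$, and the stable homotopy category. Our first main result is:

\begin{thm}\label{thm:main}
Let $Z$ be a TQFT of $2$-complexes, and let $K,K'\colon Y\to Y'$ be morphisms in $\CW$. If there is a simple homotopy equivalence $K'\to K$ that is the identity on $Y\amalg Y'$, then $Z(K)=Z(K')$. In particular, $Z$ takes the same value on every finite contractible $2$-complex as on the point.
\end{thm}

We will prove this in \S\ref{sec:simple}. The theorem has no bearing on whether the conjectures are true, and it does not apply to theories with infinite-dimensional state spaces.

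\subsection{Classical Field Theories with Local Systems}
For a finite group $Q$, the functor $\Map(-,BQ)$ turns a cospan of complexes into a span of finite groupoids of principal $Q$-bundles. Given an integer $e\geq 2$, this span carries a local system, which assigns to a bundle the cellular chains of its total space with coefficients in $\ZZ/e$. We regard these as a based and augmented complex over $\Lambda=\ZZ/e[Q]$, up to simple equivalence.

For a connected complex $K$ and a homomorphism $\phi\colon\pi_1K\to Q$, write $C(K,\phi)$ for this chain complex. Counting the fields at which the local system takes a given value $D$ yields the numbers
\[ n_D(K)=\#\{\phi\in\Hom(\pi_1K,Q) : C(K,\phi)\text{ is simply equivalent to }D\}. \]

Let us say that a $3$-deformation invariant $I$ of finite connected $2$-complexes, with values in a field, has \emph{finite rank} if for every connected graph $Y$ the matrix $I(M\cup_Y M')$ has finite rank. Here $M$ and $M'$ run over the connected $2$-complexes containing $Y$. Our second main result says that the numbers $n_D$ account for all such invariants:

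\begin{thm}\label{thm:class}
For finite connected $2$-complexes $K$ and $K'$, consider the following conditions:
\begin{enumerate}[(i)]
\item $n_D(K)=n_D(K')$ for all $Q$, $e$ and $D$.
\item Every invariant of finite rank agrees on $K$ and $K'$.
\item Every TQFT of $2$-complexes agrees on $K$ and $K'$.
\end{enumerate}
Then (i) and (ii) are equivalent, and they imply (iii). If $H_1(K;\ZZ)$ is finite, all three are equivalent, and in (iii) it suffices to consider TQFTs valued in rational super vector spaces.
\end{thm}

The proof is given in \S\ref{sec:spans} and \S\ref{sec:lin}. It produces TQFTs that distinguish complexes with the same fundamental group and Euler characteristic (Example~\ref{ex:bias}). Thus Theorem~\ref{thm:main} cannot be proved by stabilizing with $2$-spheres and then cancelling them.

\subsection{Homotopy 4-Spheres}
A finite presentation $P$ determines a $5$-dimensional spin handlebody, whose boundary we denote by $X(P)$. When $P$ is a balanced presentation of the trivial group, $X(P)$ is a homotopy $4$-sphere. These are classical test cases for the smooth Poincar\'e conjecture.

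\begin{thm}\label{thm:four}
Let $Z$ be a symmetric monoidal functor from the smooth oriented $4$-dimensional bordism category to a linear target, and let $W$ be a connected bordism. If the complexes of $P$ and $P'$ are simple homotopy equivalent, then $Z(W\# X(P))=Z(W\# X(P'))$. In particular, $Z(W\# X(P))=Z(W)$ for every balanced presentation $P$ of the trivial group.
\end{thm}

We will deduce this in \S\ref{sec:four}.

\subsection{Related Work}
Quinn \cite{Qui} constructed TQFTs of $2$-complexes from semisimple symmetric categories, including ones in positive characteristic. Bobtcheva and Quinn \cite{BQ} showed that the invariants obtained by reducing modular invariants of $4$-dimensional thickenings depend only on homology when the Euler characteristic is positive. Bobtcheva \cite{Bob} described the pointed version of $\CW$ in terms of unimodular cocommutative Hopf algebras, which need not be semisimple. The closest result to Theorem~\ref{thm:main} that we know of is due to Khovanov, Krushkal and Nicholson \cite{KKN}. They prove that the universal pairing does not see the difference between simple homotopy equivalence and $3$-deformation, which rules out unitary theories. To our knowledge the general case has remained open.

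Borovik, Lubotzky and Myasnikov \cite{BLM} proved that the Andrews--Curtis conjecture cannot be disproved in a finite quotient of the free group. For contractible complexes, Theorem~\ref{thm:main} follows by combining their theorem with the reduction in \S\ref{sec:duals}. For other fundamental groups we need a relative form of their theorem that requires no redundant relator, and we prove this in \S\ref{sec:finite}. The idea of using Andrews--Curtis moves to push the difference of two presentations into higher commutators goes back to Hog-Angeloni and Metzler \cite{HM}.

In dimension $4$, Reutter \cite{Reu} showed that semisimple TQFTs are invariants of stable diffeomorphism, which gives Theorem~\ref{thm:four} for such theories. Reutter and Schommer-Pries \cite{RSP} used linearized spans with local systems, in the spirit of \cite{FHLT}, to prove a converse under a finiteness hypothesis. Limits on arbitrary TQFTs in higher dimensions were found by Gripaios and Randal-Williams \cite{GRW} and by Novey \cite{Nov}. Like \cite{GRW}, we exploit the residual finiteness of finitely generated linear groups, an idea due to Mal'cev.

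\subsection{Overview}
We fix notation in \S\ref{sec:back}. In \S\ref{sec:duals} we use dualizability to pass from a TQFT to a finite quotient of a free group. We study Andrews--Curtis moves in finite groups in \S\ref{sec:finite} and relate them to Whitehead torsion in \S\ref{sec:prof}, which lets us prove Theorem~\ref{thm:main} in \S\ref{sec:simple}. The classical theories are analyzed in \S\ref{sec:spans} and linearized in \S\ref{sec:lin}. Finally, \S\ref{sec:four} treats $4$-manifolds.

\section{Background and Notation}\label{sec:back}
In this section we collect the standard facts that we will use. All complexes and graphs are finite, and connected ones are non-empty.

\subsection{Presentations}
Let $G$ be a group. The \emph{Andrews--Curtis moves} on $r=(r_1,\dots,r_m)\in G^m$ replace one entry $r_i$ by $r_ir_j$ with $j\neq i$, by $r_i^{-1}$, or by $gr_ig^{-1}$ with $g\in G$. Tuples related by a sequence of moves are called \emph{AC-equivalent}. Such sequences can permute the entries, and can multiply an entry on either side by any element of the normal closure of the other entries. Moves preserve the normal closure $\ncl{r}$, and they lift along surjective homomorphisms.

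Write $F(x)$ for the free group on a finite set $x$, and $K_r$ for the complex of the presentation $\langle x\mid r\rangle$. A \emph{prolongation} adds a new generator $y$ and a relator $yw^{-1}$ with $w\in F(x)$. Moves and prolongations change $K_r$ by a $3$-deformation, and every connected $2$-complex $3$-deforms to some $K_r$.

There is a relative version. A connected $2$-complex containing a connected graph $L$ can be $3$-deformed, relative to $L$, to a complex obtained from $L\vee\bigvee_x S^1$ by attaching $2$-cells along a tuple in the free group $\pi_1L*F(x)$. Moves and prolongations are then $3$-deformations relative to $L$. See \cite[Chapter I]{HMS} for these facts.

\subsection{Based Complexes over Finite Rings}
Let $\Lambda=\ZZ/e[Q]$ with $Q$ finite and $e\geq2$, and put $\Wh(\Lambda)=K_1(\Lambda)/{\pm Q}$. A finite ring has stable rank $1$, so the stability theorems of Bass and Vaserstein \cite{Bas,Vas} apply. They say that $\Lambda^\times\to K_1(\Lambda)$ is surjective, and that for $m\geq3$ the kernel of $\mathrm{GL}_m(\Lambda)\to K_1(\Lambda)$ is generated by the elementary $m\times m$ matrices. In particular, $\Wh(\Lambda)$ is finite.

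\begin{defn}
A \emph{$\Lambda$-complex} is a chain complex $C_2\to C_1\to C_0$ of finitely generated based free left $\Lambda$-modules, with a $\Lambda$-linear augmentation $H_0(C)\to\ZZ/e$. A \emph{simple equivalence} is a chain homotopy equivalence that preserves the augmentations and has trivial torsion in $\Wh(\Lambda)$. For a connected $2$-complex $K$ and $\phi\colon\pi_1K\to Q$, we set
\[ C(K,\phi)=\Lambda\otimes_{\ZZ[\pi_1K]}C_*(\widetilde K), \]
with its usual augmentation and a basis of lifted cells.
\end{defn}

Torsion is additive under composition and in based short exact sequences, and is natural in the ring \cite{Coh}. In particular, the numbers $n_D(K)$ depend only on the simple homotopy type of $K$.

\section{Duals and Finite Quotients}\label{sec:duals}
In this section we show that if a TQFT separates two tuples of relators, then so does a finite quotient of the free group.

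\begin{defn}
Let $H$ be a group and $E$ a $k$-module. A function $f\colon H\to E$ is \emph{representative} if its translates $t\mapsto f(u^{-1}t)$, for $u\in H$, span a finitely generated $k$-module. A \emph{representative invariant} is a function $I$ on finite presentations, with values in a $k$-module, such that:
\begin{enumerate}[(1)]
\item $I$ is unchanged by Andrews--Curtis moves, prolongations, and renaming of generators;
\item for all $x$ and $m$, the function $t\mapsto I\langle x\mid t\rangle$ on the group $F(x)^m$ is representative.
\end{enumerate}
\end{defn}

\begin{propn}\label{propn:rep}
Every TQFT of $2$-complexes, and every invariant of finite rank, gives a representative invariant by evaluation on presentation complexes.
\end{propn}

The finiteness comes from the following analogue of the dualizability of spans in \cite{Hau}:

\begin{lemma}\label{lem:dual}
Every object $Y$ of $\CW$ is its own dual. Hence for every TQFT $Z$ and all graphs $Y,Y'$, the $k$-module $\Hom(Z(Y),Z(Y'))$ is finitely generated.
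\end{lemma}
\begin{proof}
The cylinder on $Y$ can be read as a morphism $\emptyset\to Y\amalg Y$ or as a morphism $Y\amalg Y\to\emptyset$. Both composites in the triangle identities are again cylinders. So $Z(Y)$ is self-dual, and the module in question is $\Hom(\one,Z(Y\amalg Y'))$ with $Z(Y\amalg Y')$ dualizable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propn:rep}]
Condition (1) is clear. For (2), let $Y$ be the wedge of circles labelled by $x$ and by new letters $z_1,\dots,z_m$. For $t\in F(x)^m$, let $M_t$ be obtained from $Y$ by attaching $2$-cells along the words $z_it_i$. Then $M_u\cup_YM_t$ is the complex of the presentation $\langle x,z\mid z_iu_i,\ z_it_i\rangle$. We can replace $z_it_i$ by $(z_iu_i)^{-1}z_it_i=u_i^{-1}t_i$ and then undo $m$ prolongations. This gives a $3$-deformation
\begin{equation}\label{eq:cut}
 M_u\cup_Y M_t\ \sim\ K_{u^{-1}t}.
\end{equation}
For an invariant of finite rank, the translates are therefore rows of a matrix of finite rank.

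For a TQFT, we get $Z(K_{u^{-1}t})=Z(M_u)\circ Z(M_t)$. So the translates lie in the image of the linear map sending $\lambda\in\Hom(Z(Y),\one)$ to the function $t\mapsto\lambda\circ Z(M_t)$. This image is finitely generated by Lemma~\ref{lem:dual}, and $k$ is Noetherian.
\end{proof}

\begin{remark}
Only gluing along wedges of circles was used. The argument therefore also applies to pointed variants of $\CW$, where the tensor product is the wedge sum.
\end{remark}

\begin{propn}\label{propn:malcev}
Let $F$ be a finitely generated free group, and let $f\colon F^m\to E$ be a representative function that is invariant under Andrews--Curtis moves. Suppose $a\neq a'$ are values of $f$. Then $F$ has a finite quotient $G$ such that, whenever $f(t)=a$ and $f(t')=a'$, the images of $t$ and $t'$ in $G^m$ are not AC-equivalent.
\end{propn}
\begin{proof}
The group $H=F^m$ acts by translation on the span $V$ of the translates of $f$. Choose a finite generating set of $V$ containing $f$, and a finite generating set of $H$ closed under inverses. The action of the latter on the former can be written using finitely many elements of $k$; let $k_0$ be the subring they generate. The $k_0$-span $V_0$ of the chosen generators of $V$ is then $H$-invariant. Let $E_0$ be the image of $V_0$ under evaluation at $1$. This is a finitely generated $k_0$-module, and it contains $f(t)=(t^{-1}f)(1)$ for all $t$.

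Choose a maximal ideal $\mathfrak m$ of $k_0$ containing the annihilator of $a-a'$. By Krull's intersection theorem, $a-a'\notin\mathfrak m^cE_0$ for some $c$. The field $k_0/\mathfrak m$ is finitely generated as a ring, hence finite, so $V_0/\mathfrak m^cV_0$ is finite. Thus $H$ acts on this module through $G^m$ for some finite quotient $G$ of $F$.

It follows that $f$ descends to a function $G^m\to E_0/\mathfrak m^cE_0$. This function is invariant under moves, since moves lift to $F$. It takes different values on the images of $t$ and $t'$.
\end{proof}

\section{Andrews--Curtis Moves in Finite Groups}\label{sec:finite}
In this section we reduce AC-equivalence in a finite group to a question about modules:

\begin{thm}\label{thm:finite}
Let $N$ be a normal subgroup of a finite group $G$, and let $m\geq2$. Suppose that $r,r'\in N^m$ both have normal closure $N$ in $G$, and that $r_i\equiv r_i'$ modulo $[N,N]$ for all $i$. Then $r$ and $r'$ are AC-equivalent in $G$.
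\end{thm}

For $N=G$ this is the main theorem of \cite{BLM}. Throughout this section, ``normal'' and ``conjugate'' refer to $G$, and $m\geq 2$. The proof is an induction, with two kinds of inductive step.

\begin{lemma}\label{lem:nonnil}
Let $L$ be minimal among the non-trivial normal subgroups contained in $N$ that satisfy $[L,N]=L$. Then any two tuples $r,r'\in N^m$ that have normal closure $N$ and are congruent modulo $L$ are AC-equivalent.
\end{lemma}
\begin{proof}
Let $L_1$ be the intersection of $L$ with the hypercentre of $N$. Since $[L,N]=L\neq1$, we have $L_1\neq L$. If $L_0$ is a normal subgroup properly contained in $L$, then the sequence $L_0\supseteq[L_0,N]\supseteq[[L_0,N],N]\supseteq\cdots$ stabilizes, and by minimality it stabilizes at $1$. Thus $L_0\subseteq L_1$.

Call $g\in N$ \emph{active} if it does not centralize $L/L_1$. The inactive elements form a normal subgroup, which is not all of $N$ because $[L,N]=L$. So every tuple with normal closure $N$ has an active entry. If $g$ is active, then $[\ncl{g},L]$ is a normal subgroup contained in $L$ but not in $L_1$. It must equal $L$, and hence $L\subseteq\ncl{g}$. Thus, if one entry of a tuple is active, we may multiply the other entries by arbitrary elements of $L$.

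Choose an active entry $r_j$ and an index $l\neq j$. If $r_l$ is inactive, multiply the $l$th entry by the $j$th in both tuples. We may therefore assume that $r$ has two active entries.

Now let $r'_i$ be an active entry of $r'$, and use it to change all the other entries of $r'$ to those of $r$. One of these new entries is active, so we can then change $r_i'$ to $r_i$.
\end{proof}

\begin{lemma}\label{lem:nil}
Suppose $N$ is nilpotent of class $s\geq2$, and let $L$ be the last non-trivial term of its lower central series. If $r\in N^m$ has normal closure $N$, then every tuple congruent to $r$ modulo $L$ is AC-equivalent to $r$.
\end{lemma}
\begin{proof}
The subgroup $L$ is central in $N$. It is generated by the values of the iterated commutator $\beta\colon N^s\to L$, which is a homomorphism in each variable and is unchanged when a variable is multiplied by an element of $L$. Hence $L$ is generated by elements $c=\beta(u_1,\dots,u_s)$ in which each $u_a$ is conjugate to an entry of $r$.

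It suffices to show that, for every such $c$, every tuple $t\equiv r$ modulo $L$, and every index $i$, we can replace $t_i$ by $t_ic$. We will repeatedly use the following observation: a value of $\beta$ lies in $\ncl{g}$ as soon as one of its arguments is congruent modulo $L$ to a conjugate of $g$.

If some $u_a$ is conjugate to $r_j$ with $j\neq i$, then $c\in\ncl{t_j}$ and we are done. Otherwise all the $u_a$ are conjugate to $r_i$. Write $u_1=gr_ig^{-1}$, choose $j\neq i$, and set
\[ d=\beta(gr_jg^{-1},u_2,\dots,u_s). \]
Then $dc=\beta(gr_jr_ig^{-1},u_2,\dots,u_s)$ lies in $\ncl{t_jt_i}$. Displaying only the $i$th and $j$th entries, we get equivalences
\[ (t_i,t_j)\sim(t_i,t_jt_i)\sim(t_idc,\,t_jt_i)\sim(t_idc,\,t_j(dc)^{-1}). \]
Both $c$ and $d$ have $u_2$ as an argument, so both lie in $\ncl{t_idc}$. The last pair is therefore equivalent to $(t_idc,t_j)$. Finally, $d\in\ncl{t_j}$, so this is equivalent to $(t_ic,t_j)$.
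\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We induct on the order of $N$. If $N$ is abelian then $r=r'$. If $N$ is nilpotent and non-abelian, let $L$ be as in Lemma~\ref{lem:nil}. If $N$ is not nilpotent, its lower central series stabilizes at a non-trivial subgroup, so there is a subgroup $L$ as in Lemma~\ref{lem:nonnil}.

In either case, the images of $r$ and $r'$ in $G/L$ are AC-equivalent by induction. After lifting the moves to $G$, we may assume that $r\equiv r'$ modulo $L$. The relevant lemma then completes the proof.
\end{proof}

\section{Torsion for Profinite Presentations}\label{sec:prof}
In this section we show that the hypothesis of Theorem~\ref{thm:finite} can be arranged when a Whitehead torsion vanishes. We allow relators to be profinite words, since this will be needed in \S\ref{sec:spans}.

Let $\hF$ be the profinite completion of a free group of rank $n$. Let $R$ be the closed normal closure of a tuple $t\in\hF^m$, and put $\Gamma=\hF/R$. For $j\geq2$, let $Q_j(\Gamma)$ be the finite quotient of $\Gamma$ by the intersection of its open subgroups of index at most $j$. Set
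\[ \Lambda_j=\ZZ/j!\,[Q_j(\Gamma)],\qquad \hL=\varprojlim\Lambda_j. \]
Thus $\hL$ is the completed group ring of $\Gamma$ over $\widehat{\ZZ}$. Conjugation makes the topological abelianization $R^{\ab}$ a $\hL$-module, and there is an exact sequence
\begin{equation}\label{eq:lyndon}
0\to R^{\ab}\to\hL^n\to\hL\to\widehat{\ZZ}\to0,
\end{equation}
whose first map is given by Fox derivatives. (See \cite[\S5.6]{NSW}, and take the product over all primes.)

The classes $[t_i]$ generate $R^{\ab}$, since they span a submodule that is both dense and compact. They therefore define a based and augmented complex
\[ C(t)=(\hL^m\to\hL^n\to\hL), \]
which is exact in degree $1$. When $t$ consists of ordinary words, $\Lambda_j\otimes_{\hL}C(t)$ is the cellular complex $C(K_t,\phi_j)$, where $\phi_j\colon\pi_1K_t\to Q_j(\Gamma)$ is the projection.

We call a chain map of such complexes \emph{levelwise simple} if it becomes a simple equivalence over every $\Lambda_j$. Such a map preserves the augmentations to $\widehat{\ZZ}$.

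\begin{propn}\label{propn:core}
Suppose $t\in\hF^m$ and $t'\in\hF^{m'}$ have the same closed normal closure $R$, that $m\geq3$, and that there is a levelwise simple chain map $h\colon C(t')\to C(t)$. Then $m=m'$, and the images of $t$ and $t'$ are AC-equivalent in every finite continuous quotient of $\hF$.
\end{propn}
\begin{proof}
The two complexes agree in degrees at most $1$. Since $h$ preserves the augmentation, we can write $h_0-1=\partial\sigma_0$. The map $h_1-1-\sigma_0\partial$ then lands in the $1$-cycles of $C(t)$, so it equals $\partial\sigma_1$ for some $\sigma_1$. After changing $h$ by the homotopy $\sigma$, we may assume that $h_0$ and $h_1$ are identities.

Let $A$ be the matrix of $h_2$. Over $\Lambda_j$, the map $h$ is a simple equivalence that is the identity on the subcomplex in degrees at most $1$. Hence $A$ is invertible over $\Lambda_j$, so that $m=m'$, and its class in $\Wh(\Lambda_j)$ is trivial. Moreover, $\partial h_2=\partial$ and the first map in \eqref{eq:lyndon} is injective, so
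\[ [t'_a]=\sum_b A_{ab}[t_b]\quad\text{in }R^{\ab}. \]

Let $G$ be a finite continuous quotient of $\hF$, and let $N$ be the image of $R$. For large $j$, the action of $\hL$ on $N^{\ab}$ factors through $\Lambda_j$. As $m\geq3$, the image of $A$ in $\mathrm{GL}_m(\Lambda_j)$ is a product of matrices of two kinds: elementary matrices with off-diagonal entry $\pm q$, and diagonal matrices with entries $\pm q$, where $q\in Q_j(\Gamma)$.

The action of each such matrix on $(N^{\ab})^m$ is induced by Andrews--Curtis moves in $G$. So the image of $t$ is AC-equivalent to a tuple that is congruent to the image of $t'$ modulo $[N,N]$. Now Theorem~\ref{thm:finite} applies.
\end{proof}

\section{Simple Homotopy Invariance}\label{sec:simple}
We can now combine the results of the last three sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:dual} we may regard $K$ and $K'$ as morphisms $\emptyset\to L$, where $L=Y\amalg Y'$. Since $Z$ is monoidal, we may assume that they are connected.

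We next reduce to the case where $L$ is connected. If $L^+$ is a graph with $L\subseteq L^+\subseteq K$, then $K\colon\emptyset\to L$ is the composite of $K\colon\emptyset\to L^+$ with the mapping cylinder of $L\subseteq L^+$, read as a morphism $L^+\to L$. So it suffices to treat an enlargement of $L$ common to $K$ and $K'$. If $L$ is empty we add a base point. Otherwise we join the components of $L$ by new edges. Each edge is added to $K'$ by an elementary expansion that makes it homotopic to a path in $K'$, and to $K$ by one that makes it homotopic to the image of this path. The equivalence extends to a simple homotopy equivalence that is the identity on the enlarged graph.

With $L$ connected, we may assume that $K$ and $K'$ are given by presentations relative to $L$, with additional generators $x$ and $y$ respectively, and that $K$ has at least three $2$-cells. The equivalence identifies their fundamental groups, compatibly with the maps from $\pi_1L$. Prolong the first presentation by expressing each element of $y$ as a word in $\pi_1L*F(x)$, and the second by expressing each element of $x$ as a word in $\pi_1L*F(y)$.

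This produces tuples $t$ and $t'$ in $F=\pi_1L*F(x,y)$ with the same normal closure. Their complexes represent the morphisms $K$ and $K'$, and are related by a simple homotopy equivalence inducing the identity of $F/\ncl{t}$. Its effect on the chains of the universal covers gives, after completion, a levelwise simple map $C(t')\to C(t)$. By Proposition~\ref{propn:core}, the tuples have the same length $m$ and are AC-equivalent in every finite quotient of $F$.

For $v\in F^m$, let $f(v)\in\Hom(\one,Z(L))$ be the value of $Z$ on the complex with relators $v$. This function is invariant under moves. The deformation \eqref{eq:cut} is valid relative to $L$, if we cut along the wedge $L'$ of $L$ with circles labelled by $x$, $y$ and $z$. Attaching a cylinder on $L$ makes $M_u$ a morphism $L'\to L$, and then $f(u^{-1}v)=Z(M_u)\circ Z(M_v)$. Since $\Hom(Z(L'),Z(L))$ is finitely generated, $f$ is representative. Proposition~\ref{propn:malcev} now shows that $f(t)=f(t')$, that is, $Z(K)=Z(K')$.

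The last assertion follows because the Whitehead group of the trivial group vanishes.
\end{proof}

\section{Spans with Local Systems of Chain Complexes}\label{sec:spans}
In this section we prove that the classical invariants $n_D$ determine all representative invariants, and that they themselves have finite rank.

\begin{propn}\label{propn:determine}
Let $P=\langle x\mid r\rangle$ and $P'=\langle y\mid r'\rangle$ be finite presentations with $n_D(K_r)=n_D(K_{r'})$ for all $Q$, $e$ and $D$. Then $I(P)=I(P')$ for every representative invariant $I$.
\end{propn}

For the proof we first assemble the finite levels:

\begin{lemma}\label{lem:limit}
In this situation, the profinite completions $\Gamma$ and $\Gamma'$ of the two fundamental groups can be identified so that there is a levelwise simple chain map $C(r')\to C(r)$.
\end{lemma}
\begin{proof}
Take $Q=Q_j(\Gamma)$, $e=j!$ and $D=C(K_r,\phi_j)$. Since $n_D(K_{r'})>0$, there is a homomorphism $\phi'\colon\Gamma'\to Q$ such that $C(K_{r'},\phi')$ is simply equivalent to $D$. Comparing $H_0$ shows that $\phi'$ is surjective. The subgroups of index at most $j$ in $Q$ intersect trivially, so $\phi'$ factors through a surjection $Q_j(\Gamma')\to Q_j(\Gamma)$. By symmetry these groups have the same order, so this is an isomorphism.

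Let $S_j$ be the set of pairs consisting of an isomorphism $\theta\colon Q_j(\Gamma')\to Q_j(\Gamma)$ and a simple equivalence $C(K_{r'},\theta\phi'_j)\to C(K_r,\phi_j)$, where $\phi_j'$ is the projection to $Q_j(\Gamma')$. This set is finite, and we have just seen that it is non-empty. Since $Q_j(Q_{j+1}(\Gamma))=Q_j(\Gamma)$, and likewise for $\Gamma'$, base change defines maps $S_{j+1}\to S_j$. The inverse limit is non-empty, and any of its elements gives the required data.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propn:determine}]
After prolongation we may assume that $r$ has at least three entries. Identify $\Gamma'$ with $\Gamma$ as in Lemma~\ref{lem:limit}, and let $F=F(x,y)$. Choose profinite words $w_b$ in $x$ and $v_a$ in $y$ that have the same images in $\Gamma$ as $y_b$ and $x_a$, respectively. The tuples
\[ t=(r,\ y_bw_b^{-1}),\qquad t'=(r',\ x_av_a^{-1}) \]
both have the kernel of $\hF\to\Gamma$ as their closed normal closure.

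The cokernel of the inclusion $C(r)\to C(t)$ is concentrated in degrees $1$ and $2$, with the identity matrix as its differential. This inclusion is therefore a levelwise simple chain homotopy equivalence, and so is $C(r')\to C(t')$. We obtain a levelwise simple map $C(t')\to C(t)$. By Proposition~\ref{propn:core}, the tuples have the same length $m$ and are AC-equivalent in every finite quotient of $F$.

Suppose that $I(P)\neq I(P')$. Both are values of the function $f(u)=I\langle x,y\mid u\rangle$ on $F^m$, as we see by taking arbitrary prolongations. Let $G$ be the quotient provided by Proposition~\ref{propn:malcev} for these two values. Replace each $w_b$ by an ordinary word in $x$, and each $v_a$ by an ordinary word in $y$, with the same image in $G$. The resulting tuples are prolongations of $P$ and $P'$, so $f$ takes the values $I(P)$ and $I(P')$ on them. But their images in $G^m$ are those of $t$ and $t'$, which are AC-equivalent. This is a contradiction.
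\end{proof}

\begin{propn}\label{propn:rank}
For every $\Lambda$-complex $D$, the invariant $n_D$ has finite rank over $\QQ$.
\end{propn}
\begin{proof}
Let $K=M\cup_YM'$, with all three pieces connected and with base point in $Y$. By van Kampen's theorem the spans of fields compose by pullback:
\[ \Hom(\pi_1K,Q)=\Hom(\pi_1M,Q)\times_{\Hom(\pi_1Y,Q)}\Hom(\pi_1M',Q). \]

To describe how the local systems compose, fix $\psi\colon\pi_1Y\to Q$ and let $B=C(Y,\psi)$. An extension $\phi$ of $\psi$ over $M$ gives a complex $C=C(M,\phi)$ and an augmented map $\iota\colon B\to C$. Say that two such pairs $(C,\iota)$ have the same \emph{type} if they are related by a simple equivalence that commutes with the maps from $B$ up to homotopy.

Given extensions over both $M$ and $M'$, the complex of the glued field is simply equivalent to the mapping cone of $(\iota,-\iota')\colon B\to C\oplus C'$. Its simple equivalence class depends only on the two types. Indeed, simple equivalences $h,h'$ together with homotopies induce a map of cones, which is $h\oplus h'$ on the subcomplex $C\oplus C'$ and the identity on the quotient. Consequently,
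\begin{equation}\label{eq:pushpull}
 n_D(M\cup_YM')=\sum_\psi\sum_{(\alpha,\alpha')}n(M;\psi,\alpha)\,n(M';\psi,\alpha').
\end{equation}
Here $n(M;\psi,\alpha)$ counts the extensions of $\psi$ of type $\alpha$, and $(\alpha,\alpha')$ runs over the pairs of types that glue to $D$. It remains to see that there are only finitely many such pairs.

If $(C,\iota)$ occurs, the Mayer--Vietoris sequence gives $|H_i(C)|\leq|H_i(B)|\,|H_i(D)|$. Since $\Lambda$ is Artinian, $C$ is homotopy equivalent to a complex $T_2\to T_1\to T_0$ of finitely generated projective modules whose differentials land in the radical. Then $T_0$ is a projective cover of $H_0(C)$, and $T_1$ is a projective cover of $T_1/\partial T_2$, which has order at most $|H_1(C)|\,|T_0|$. Finally, $|T_2|\leq|H_2(C)|\,|T_1|$. So the orders of the $T_i$ are bounded in terms of $B$ and $D$.

It follows that there are finitely many possibilities, up to homotopy equivalence, for $C$ together with $\iota$ and the augmentation. Each of them contains at most $|\Wh(\Lambda)|$ types. Thus \eqref{eq:pushpull} is a finite sum, whose index set is independent of $M$ and $M'$.
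\end{proof}

\section{Linearization}\label{sec:lin}
Formula \eqref{eq:pushpull} linearizes the classical theory along connected graphs. In this section we deal with disconnected graphs, which completes the proof of Theorem~\ref{thm:class}. We start from the universal construction of \cite{BHMV}, and correct it by a Frobenius algebra whose handle element is zero.

\begin{propn}\label{propn:lin}
Let $I$ be a $\QQ$-valued invariant of finite rank such that $I(K)=0$ whenever $b_1(K)>0$. Then there is a TQFT $Z$, valued in rational super vector spaces, with $Z(K)=I(K)$ for every connected $2$-complex $K$.
\end{propn}
\begin{proof}
For a connected graph $Y$, take the vector space spanned by the connected $2$-complexes containing $Y$, with the symmetric form $I(M\cup_YM')$. Let $V(Y)$ be its quotient by the radical. This is finite-dimensional and carries a non-degenerate form.

Let $K$ be a connected morphism of $\CW$ whose source and target together have components $Y_1,\dots,Y_s$. The function
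\[ (M_1,\dots,M_s)\mapsto I(K\cup M_1\cup\dots\cup M_s) \]
defines a multilinear form on the spaces $V(Y_i)$, since in each variable it is the pairing with a connected complex. Using the non-degenerate forms, we regard it as a linear map $V(K)$ from the tensor product of the incoming spaces to that of the outgoing ones. We extend $V$ to all objects and morphisms by tensoring over components. Cylinders are sent to identities.

Given composable morphisms $K$ and $K'$, let $\Delta$ be the graph with a vertex for each component of $K$ or $K'$, and an edge for each component of the graph along which they are glued. There are two cases.
\begin{enumerate}[(a)]
\item If $\Delta$ is a forest, then $V(K'\circ K)=V(K')V(K)$. To see this, glue along one edge of $\Delta$ at a time. Each step joins two distinct connected complexes along a connected graph $Y$. Once the other boundary components are capped off, the identity to be checked is the definition of the form on $V(Y)$.
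\item If $\Delta$ has a cycle, then some component of $K'\circ K$ has $b_1>0$, and this remains true however its boundary components are capped off. Hence $V(K'\circ K)=0$.
\end{enumerate}

Now let $A$ be the exterior algebra on two odd generators $\theta_1,\theta_2$. Give it the even functional $\epsilon$ with $\epsilon(1)=\epsilon(\theta_1\theta_2)=1$. This is a commutative Frobenius algebra in super vector spaces, so it defines a TQFT of oriented surfaces. For its handle element $\eta$, the number $\epsilon(\eta a)$ is the supertrace of multiplication by $a$. This vanishes for all $a$, since $A$ is local and has superdimension $0$. Thus $\eta=0$, and every connected surface of positive genus is sent to zero.

Assign to a graph $Y$ the space $A(Y)=A^{\otimes\pi_0Y}$. Assign to a morphism $K$ the map $A(K)$ obtained by replacing each component of $K$ with a surface of genus zero that has one boundary circle for each boundary component. In case (a) we have $A(K')A(K)=A(K'\circ K)$. In case (b) the glued surface has a component of positive genus, so $A(K')A(K)=0$.

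Set $Z=V\otimes A$, with $V$ purely even. In case (a) both factors respect composition. In case (b) both $Z(K'\circ K)$ and $Z(K')Z(K)$ vanish. So $Z$ is a functor, and it is symmetric monoidal because it is defined by tensoring over components. For a connected complex without boundary, $Z(K)=I(K)\epsilon(1)=I(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Condition (i) implies (ii) and (iii) by Propositions~\ref{propn:rep} and~\ref{propn:determine}. Condition (ii) implies (i) by Proposition~\ref{propn:rank}.

Suppose that (iii) holds for rational super vector spaces and that $H_1(K;\ZZ)$ is finite. Choose a prime $p$ not dividing its order. Let $\delta$ be the invariant that equals $1$ on complexes with $H_1(-;\FF_p)=0$, and $0$ on all others.

We have $\delta(M\cup_YM')=1$ exactly when $H_1(Y;\FF_p)$ surjects onto both $H_1(M;\FF_p)$ and $H_1(M';\FF_p)$, and is the sum of the two kernels. There are only finitely many possible kernels, so $\delta$ has finite rank. Entrywise products of matrices of finite rank have finite rank, so the same holds for $\delta n_D$.

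Proposition~\ref{propn:lin} therefore applies to both $\delta$ and $\delta n_D$. The first gives $\delta(K')=\delta(K)=1$, and the second then gives $n_D(K')=n_D(K)$.
\end{proof}

\begin{remark}
We do not know whether (iii) implies (i) when $H_1(K;\ZZ)$ is infinite.
\end{remark}

\begin{ex}\label{ex:bias}
For $s=1,2$, let $K^{(s)}$ be the complex of Metzler's presentation \cite{Met}
\[ \langle a,b,c\mid a^5,\ b^5,\ c^5,\ [a^s,b],\ [a,c],\ [b,c]\rangle \]
of $Q=(\ZZ/5)^3$. We claim that a TQFT distinguishes $K^{(1)}$ from $K^{(2)}$; the computation is a version of Metzler's bias invariant.

Take $e=5$ and $D=C(K^{(1)},\mathrm{id})$, so that $n_D(K^{(1)})>0$. Suppose there is a simple equivalence $h\colon C(K^{(2)},\phi)\to D$. Comparing $H_0$ shows that $\phi$ is an automorphism of $Q$. After base change along $\FF_5[Q]\to\FF_5$, all differentials vanish. The natural surjections $H_i(K^{(s)};\FF_5)\to H_i(Q;\FF_5)$ are isomorphisms for $i\leq2$, since both sides have dimensions $1,3,6$. As $h$ is an augmented map between truncated free resolutions, it induces $\phi_*$ on these groups.

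Let $d$ be the determinant of $\phi_*$ on $H_1$. Its determinant on $H_2(Q;\FF_5)$, which is a natural extension of $Q$ by $\bigwedge^2Q$, is then $d^3$. The two cellular bases of $H_*(Q;\FF_5)$ agree in degrees at most $2$, except that the cell $[a^2,b]$ represents twice the class of $[a,b]$. So the torsion of $h$ maps to $2d^2=\pm2$ in $\FF_5^\times/{\pm1}$, which is non-trivial.

This contradiction shows that $n_D(K^{(2)})=0$, and the claim follows from Theorem~\ref{thm:class}.
\end{ex}

\section{Homotopy 4-Spheres}\label{sec:four}
In this section we prove Theorem~\ref{thm:four} by thickening the decomposition \eqref{eq:cut}.

\begin{defn}
Let $P=\langle x\mid t\rangle$ be a finite presentation. Let $H(x)$ be a regular neighbourhood of $\bigvee_xS^1$ in $\mathbb R^5$, with the induced orientation and spin structure. Attach $2$-handles along disjoint circles in $\partial H(x)$ representing the $t_i$, giving each circle the unique framing for which the spin structure extends. We write $N(P)$ for the resulting manifold, and set $X(P)=\partial N(P)$.
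\end{defn}

This is well-defined, because homotopic links of circles in a $4$-manifold are isotopic.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $I(P)\in\Hom(\one,Z(S^3))$ be the value of $Z$ on $X(P)$ with an open ball removed. We claim that $I$ is a representative invariant.

Inverting or conjugating a relator does not change its attaching circle. Multiplying one relator by another is a handle slide, and a prolongation adds a cancelling pair of handles. These operations respect the condition on the spin structure, so they do not change $N(P)$.

Given $u,t\in F(x)^m$, the moves used to prove \eqref{eq:cut} therefore show that $N\langle x\mid u^{-1}t\rangle$ is obtained from $H(x,z)$ by attaching handles along the words $z_iu_i$ and $z_it_i$. Write $H(x,z)=B\times[0,1]$, where $B$ is a boundary connected sum of copies of $S^1\times D^3$. Then $\partial H(x,z)=B_-\cup_YB_+$ is the union of two copies of $B$ along $Y=\partial B$, and each copy carries the whole fundamental group.

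We may thus place the circles $z_iu_i$ and the deleted ball in the interior of $B_-$, and the circles $z_it_i$ in the interior of $B_+$. Surgery gives bordisms $B_+(t)\colon\emptyset\to Y$ and $B_-(u)\colon Y\to S^3$, where $Y$ is independent of $u$ and $t$, and
\[ I\langle x\mid u^{-1}t\rangle=Z(B_-(u))\circ Z(B_+(t)). \]
Closed $3$-manifolds are dualizable in the bordism category, so $\Hom(Z(Y),Z(S^3))$ is finitely generated. The claim follows as in the proof of Proposition~\ref{propn:rep}.

If the complexes of $P$ and $P'$ are simple homotopy equivalent, they have the same invariants $n_D$. Hence $I(P)=I(P')$ by Proposition~\ref{propn:determine}. Gluing to $W$ with a ball removed gives $Z(W\#X(P))=Z(W\#X(P'))$.

Finally, the complex of a balanced presentation of the trivial group is contractible. It is therefore simple homotopy equivalent to the complex of the empty presentation, whose associated $4$-manifold is $S^4$.
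\end{proof}

\begin{thebibliography}{BHMV}

\bibitem[AC]{AC} J.~J. Andrews and M.~L. Curtis, \emph{Free groups and handlebodies}, Proc. Amer. Math. Soc. \textbf{16} (1965).

\bibitem[Bas]{Bas} H. Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.

\bibitem[BHMV]{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology \textbf{34} (1995).

\bibitem[Bob]{Bob} I. Bobtcheva, \emph{Algebraic characterisation of the category of cobordisms of $2$-dimensional CW-complexes and the Andrews--Curtis conjecture}, preprint, 2023.

\bibitem[BQ]{BQ} I. Bobtcheva and F. Quinn, \emph{The reduction of quantum invariants of $4$-thickenings}, Fund. Math. \textbf{188} (2005).

\bibitem[BLM]{BLM} A.~V. Borovik, A. Lubotzky and A.~G. Myasnikov, \emph{The finitary Andrews--Curtis conjecture}, in: Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math. \textbf{248}, Birkh\"auser, 2005.

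\bibitem[Coh]{Coh} M.~M. Cohen, \emph{A course in simple-homotopy theory}, Springer, 1973.

\bibitem[FHLT]{FHLT} D.~S. Freed, M.~J. Hopkins, J. Lurie and C. Teleman, \emph{Topological quantum field theories from compact Lie groups}, in: A celebration of the mathematical legacy of Raoul Bott, Amer. Math. Soc., 2010.

\bibitem[GRW]{GRW} B. Gripaios and O. Randal-Williams, \emph{TQFTs do not detect the Milnor sphere}, arXiv:2601.20828.

\bibitem[Hau]{Hau} R. Haugseng, \emph{Iterated spans and classical topological field theories}, Math. Z. \textbf{289} (2018).

\bibitem[HM]{HM} C. Hog-Angeloni and W. Metzler, \emph{Andrews--Curtis-Operationen und h\"ohere Kommutatoren der Relatorengruppe}, J. Pure Appl. Algebra \textbf{75} (1991).

\bibitem[HMS]{HMS} C. Hog-Angeloni, W. Metzler and A.~J. Sieradski (eds.), \emph{Two-dimensional homotopy and combinatorial group theory}, London Math. Soc. Lecture Note Ser. \textbf{197}, 1993.

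\bibitem[KKN]{KKN} M. Khovanov, V. Krushkal and J. Nicholson, \emph{On the universal pairing for $2$-complexes}, Bull. Lond. Math. Soc. (2025).

\bibitem[Met]{Met} W. Metzler, \emph{\"Uber den Homotopietyp zweidimensionaler CW-Komplexe und Elementartransformationen bei Darstellungen von Gruppen durch Erzeugende und definierende Relationen}, J. Reine Angew. Math. \textbf{285} (1976).

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Nov]{Nov} K. Novey, \emph{Failure of ordinary TQFTs to distinguish homotopy type}, arXiv:2610.05480.

\bibitem[Qui]{Qui} F. Quinn, \emph{Lectures on axiomatic topological quantum field theory}, in: Geometry and quantum field theory, IAS/Park City Math. Ser. \textbf{1}, Amer. Math. Soc., 1995.

\bibitem[Reu]{Reu} D. Reutter, \emph{Semisimple $4$-dimensional topological field theories cannot detect exotic smooth structure}, arXiv:2001.02288.

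\bibitem[RSP]{RSP} D. Reutter and C. Schommer-Pries, \emph{Semisimple field theories detect stable diffeomorphism}, arXiv:2206.10031.

\bibitem[Vas]{Vas} L.~N. Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR-Sb. \textbf{8} (1969).

\bibitem[Wri]{Wri} P. Wright, \emph{Group presentations and formal deformations}, Trans. Amer. Math. Soc. \textbf{208} (1975).

\end{thebibliography}

\end{document}
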